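\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\M{{\mathbb M}}
\def\bA{{\mathbb A}}
\def\bL{{\mathbb L}}
\def\HH{{\mathcal H}}
\def\BB{{\mathcal B}}
\def\EE{{\mathcal E}}
\def\NN{{\mathcal N}}
\def\OO{{\mathcal O}}
\def\QQ{{\mathcal Q}}
\def\D{\partial}
\def\eps{\epsilon}
\def\la{\lambda}
\def\half{\frac12}
\def\jq{\langle q\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Gravity-capillary waves with bounded velocity]{Gravity-capillary waves with bounded velocity: well-posedness and a sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

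\begin{abstract}
We prove that the gravity-capillary water waves system on $\R^d$ or $\T^d$, over an arbitrary bottom, is locally well-posed for large data in $H^{s+\half}\times H^s$ when $s>\frac d2+1$ for $d\ge2$, and when $s>\frac74$ for $d=1$. This lowers the previous thresholds by $\frac47$ and $\frac14$ of a derivative respectively. For periodic three-dimensional waves the result is sharp up to the endpoint: on $\T^2$ we prove ill-posedness for $\frac32<s<2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the initial value problem for an incompressible, irrotational fluid whose free surface moves under gravity and surface tension.

Let $\M$ be $\R^d$ or $\T^d=(\R/2\pi\Z)^d$. The fluid fills the part of a fixed connected open set $\OO\subseteq\M\times\R$ which lies below a graph $y=\eta(t,x)$. No regularity is required of the bottom. We say that $\eta$ has depth $h>0$ if
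\begin{equation}\label{depth}
\{(x,y):y>\eta(x)-h\}\subseteq\OO.
\end{equation}
This is the usual strip condition, since the part of $\OO$ above the surface plays no role. It includes the case of infinite depth.

Let $\psi$ be the trace of the velocity potential on the surface. Let $G(\eta)\psi=(\D_y\phi-\nabla\eta\cdot\nabla\phi)|_{y=\eta}$, where $\phi$ is the variational harmonic extension of $\psi$ with the Neumann condition on the bottom. With gravity and surface tension normalized to $1$, the unknown $u=(\eta,\psi)$ solves
\begin{equation}\label{ww}
\begin{cases}
\D_t\eta=G(\eta)\psi,\\
\displaystyle\D_t\psi=-\eta+\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\half|\nabla\psi|^2+\half\frac{(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)^2}{1+|\nabla\eta|^2}.
\end{cases}
\end{equation}
As Zakharov \cite{Z} observed, this is $\D_tu=J\nabla\EE(u)$, where $J(a,b)=(b,-a)$ and
\[
\EE(u)=\int\tfrac12\psi G(\eta)\psi+\tfrac12\eta^2+\sqrt{1+|\nabla\eta|^2}-1\,dx.
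\]
We write $\HH^s=H^{s+\half}\times H^s$, with norm $\|\cdot\|_s$. Without gravity and bottom, \eqref{ww} is invariant under $u\mapsto(\la^{-1}\eta,\la^{-\half}\psi)(\la^{\frac32}t,\la x)$, so the critical index is $s_c=\frac d2+\half$. The index $\frac d2+\frac32$, which is called critical in \cite{Ai}, is the one above which the curvature is bounded.

\

Alazard-Burq-Zuily \cite{ABZ1} proved well-posedness for $s>\frac d2+2$, where the velocity is Lipschitz. Strichartz estimates for $d=1$ were obtained by Christianson-Hur-Staffilani \cite{CHS} and Alazard-Burq-Zuily \cite{ABZ2}. De Poyferr\'e-Nguyen \cite{PN0,PN} used such estimates to reach $s>\frac d2+2-\frac3{10}$ for $d\ge2$. They asked in \cite{PN0} whether the problem is solvable for $s>\frac d2+\frac32$. To our knowledge, the best result for $d\ge2$ is that of Ai \cite{Ai},
\[
s>\frac d2+2-\frac37.
\]
For $d=1$, Nguyen \cite{N} reached $s>\frac94$. Wan \cite{W} then reached $s>2$ (in our indexing) by modified energies, in infinite depth and with a smallness condition on a lower norm.

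The works \cite{PN,N,Ai} control the Lipschitz norm of the velocity in $L^1_t$. For $d\ge2$ that approach would stop at $\frac d2+\frac54$, even with the Strichartz estimates of the flat surface.

\

Our first result shows that for $d\ge2$ it suffices for $s$ to be large enough to make the velocity bounded. In particular it answers the question of de Poyferr\'e-Nguyen in every dimension.

\begin{theorem}\label{t:main}
Let $\M=\R^d$ or $\T^d$,
\[
\begin{aligned}
&s>\tfrac74,&&p=4,&&\text{if }d=1,\\
&s>\tfrac d2+1,&&p>2,&&\text{if }d\ge2,
\end{aligned}
\]
and $0<r<s-\frac d2+\frac1p$. For all $R,h>0$ there is $T>0$ with the following property. If $\|u_0\|_s\le R$ and $\eta_0$ has depth $h$, then \eqref{ww} has a solution $u\in C([0,T];\HH^s)$ with $u(0)=u_0$. It is unique among solutions in $L^\infty([0,T];\HH^s)$ with depth bounded below. Moreover,
\begin{enumerate}[i)]
\item $\eta(t)$ has depth $h/2$;
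\item $u\in L^p([0,T];C^{r+\half}\times C^r)$;
\item on this set of data, $u_0\mapsto u$ is continuous from $\HH^s$ to $C([0,T];\HH^s)$, and Lipschitz from $\HH^{-\frac14}$ to $C([0,T];\HH^{-\frac14})$.
\end{enumerate}
\end{theorem}

In the physical dimension $d=2$ the condition reads $s>2$, while $s_c=\frac32$. Our second result shows that for periodic waves the remaining half derivative cannot be gained.

\begin{theorem}\label{t:ill}
Let $\M=\T^2$, let the depth be infinite, and let $\frac32<s<2$. For every $R>1$ there are a smooth $u_0$ with $\|u_0\|_s\le R^{-1}$ and a time $0<t_*\le R^{-1}$ such that \eqref{ww} has no solution $u\in C([0,t_*];\HH^s)$ with $u(0)=u_0$ and $\sup_t\|u(t)\|_s\le R$.
\end{theorem}

Thus $s=2$ is the exact threshold on $\T^2$. We do not settle the endpoint. We also do not know whether Theorem~\ref{t:main} is optimal on $\R^d$, or on $\T^d$ with $d\ne2$.

\

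The proof of Theorem~\ref{t:main} replaces the Lipschitz norm of the velocity by the norm of $u$ in $L^2_t(C^{2+}\times C^{\frac32+})$. We first show that this norm gives Strichartz estimates on the semiclassical time scale of Burq-G\'erard-Tzvetkov \cite{BGT}. There are two reasons: the intrinsic curvature of the surface is quadratic in $\nabla^2\eta$, and the tangential velocity is a gradient. Related uses of the structure of the coefficients appear in \cite{KR,Ai0}. As in Tataru \cite{T} and Ai \cite{Ai}, the time intervals are adapted to the coefficients.

We then show that the same norm controls the energy. For $d\ge2$ three-wave resonances rule out a normal form, and we use instead that resonant waves travel in transversal directions. Transversality was used in this way for the Zakharov system in \cite{BHHT}. Our variable coefficient estimate adapts the proofs by Guth \cite{G} and Bejenaru \cite{Be} of the multilinear theorems of Bennett-Carbery-Tao \cite{BCT}. The division into a paradifferential flow and source terms, for both the full and the linearized equation, follows Ai-Ifrim-Tataru \cite{AIT}.

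Theorem~\ref{t:ill} comes from a transfer of energy along a chain of resonant triads, in the spirit of \cite{CKSTT}. See \cite{SW} for an earlier justification of the three-wave approximation for water waves.

\

Section~\ref{s:prelim} contains notation and elliptic estimates. The Strichartz and trilinear estimates are proved in Sections~\ref{s:str} and~\ref{s:tri}. Section~\ref{s:cubic} estimates the third variation of $\EE$. Theorems~\ref{t:main} and~\ref{t:ill} are proved in Sections~\ref{s:lwp} and~\ref{s:ill}.

\section{Notation and elliptic estimates}\label{s:prelim}

Fix $0<\delta<\frac14$ and $s_0=\frac d2+1+\delta$. Until Section~\ref{s:proof}, $u\in C([0,T];H^\infty)$ is a solution of \eqref{ww} of depth $h$, with $T\le1$ and
\begin{equation}\label{hyp}
\sup_t\|u(t)\|_{s_0}+\|\BB\|_{L^2}\le M,\qquad\BB(t):=1+\|\eta(t)\|_{C^{2+\delta}}+\|\psi(t)\|_{C^{\frac32+\delta}}.
\end{equation}
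We fix $0<\eps\ll\delta$. Implicit constants may depend on $d,h,M,\delta,\eps$ and the indices of the spaces. In exponents $C\eps$, the constant $C$ depends only on $d$. The exponent $N$ is arbitrarily large, and $\|\cdot\|$ is the $L^2$ norm. Unless otherwise indicated, time integrals are over an arbitrary interval $I_0\subseteq[0,T]$. We set
\begin{gather*}
q=\nabla\eta,\qquad g=\mathrm{Id}+q\otimes q,\qquad(\xi,\xi')_q=\xi\cdot g^{-1}\xi',\\
B=\jq^{-2}(G(\eta)\psi+q\cdot\nabla\psi),\qquad V=\nabla\psi-Bq.
\end{gather*}
The symbol $|\xi|_q=(\xi,\xi)_q^{1/2}$ is modified for $|\xi|\le\frac1{100}$ so as to be smooth, even and positive.

For dyadic $\la\ge1$ let $S_\la=\chi(D/\la)$, where $\chi$ is even, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. Let $P_1=S_1$ and $P_\la=S_\la-S_{\la/2}$. We define $S_\kappa$ for real $\kappa\ge1$ by linear interpolation, so that $\D_\kappa S_\kappa=\frac2kP_k$ for $\frac k2<\kappa<k$, $k$ dyadic. Put $u^\kappa=S_\kappa u$, and let $q_\kappa,B_\kappa,V_\kappa$ be computed from $u^\kappa$. Fix a dyadic $\kappa_0\ge2$ such that $\eta^\kappa$ has depth $h/2$ for $\kappa\ge\kappa_0/2$. We denote by $\underline\la$ the least dyadic number not smaller than $\max(\kappa_0,\la^{1-\eps})$. A function has frequency $\la$ if its spectrum lies in $\la/4\le|\xi|\le4\la$, or in $|\xi|\le4$ when $\la=1$.

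\subsection{Symbols}
We write $a(x,\xi)\in\Sigma_\la(A)$ if $a$ is supported in $|\xi|\lesssim\la$ and $|\D_\xi^\alpha a|\lesssim_\alpha A\la^{-|\alpha|}$. A symbol applied to a function of frequency $\la$ is understood to carry a wide cutoff at that frequency. The kernel of $\Op(a)=a(x,D)$ is $O(A\la^d\langle\la(x-y)\rangle^{-N})$, and $O_\la(A)$ denotes any operator with such a kernel.

The following rules are obtained by Taylor expanding the kernels. If $a\in\Sigma_\la(1)$ and $\nabla_x^kb\in\Sigma_\la(A)$ with $k=1$ or $2$, then
\begin{equation}\label{comp}
\Op(a)\Op(b)=\sum_{|\alpha|<k}\Op(\D_\xi^\alpha a\,D_x^\alpha b)+O_\la(\la^{-k}A).
\end{equation}
If $k=1$ and $b$ is real, then $\Op(b)$ differs by $O_\la(A/\la)$ from its adjoint and from the Weyl quantization of $b$. If $X$ is bilipschitz and $|X''|\le A$, then
\begin{equation}\label{cov}
(\Op(a)f)\circ X=\big(\Op(\tilde a)+O_\la(A/\la)\big)(f\circ X),\qquad\tilde a(y,\xi)=a(X(y),X'(y)^{-T}\xi).
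\end{equation}

Given $\mu=\la_1\le\la_2\le\la_3=\la$, we define the class $\Sigma(A)$ of symbols $m(x,\xi_1,\xi_2,\xi_3)$ in the same way, with scale $\la_j$ in $\xi_j$. We set
\[
T_m(v_1,v_2,v_3)=\iint m(x,\xi)e^{ix\cdot(\xi_1+\xi_2+\xi_3)}\prod\hat v_j(\xi_j)\,d\xi\,dx,
\]
normalized so that $T_1=\int v_1v_2v_3$. If $m\in\Sigma(A)$, this form obeys H\"older's inequality with constant $O(A)$. It also obeys the Bernstein bound
\begin{equation}\label{bern}
|T_m|\lesssim A\mu^{\frac d2}\|v_1\|\|v_2\|\|v_3\|.
\end{equation}
Rule \eqref{comp} applies in each argument, and integration by parts gives
\begin{equation}\label{ibp}
T_{m\cdot(\xi_1+\xi_2+\xi_3)}=T_{i\dv_xm}.
\end{equation}
When a symbol depends on $x$ through $q$, its $q$-derivatives are understood to obey the same bounds.

\subsection{The Dirichlet to Neumann map}
Let $\|f\|_*=\|f\|_{C^{1+\eps}}+\|f\|_{H^{1/2}}$.

\begin{lemma}\label{l:dn}
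Let $\eta,\eta'$ be bounded in $H^{s_0+\half}$ and have depth $h/2$, and let $G=G(\eta)$.
\begin{enumerate}[(a)]
\item $\|Gf\|_{H^{\sigma-1}}\lesssim\|f\|_{H^\sigma}$ for $\half\le\sigma\le s_0+\half$.
\item $\|Gf\|_{C^\alpha}\lesssim\|f\|_{C^{1+\alpha}}+\|f\|_{H^{1/2}}$ for $0<\alpha\le\half+\delta$, and
\[
\|(G(\eta)-G(\eta'))f\|_{L^\infty}\lesssim\|\eta-\eta'\|_{C^{1+\eps}}\|f\|_*.
\]
If $\eta$ and $f$ have spectrum in $|\xi|\le4\kappa$, then $\|\nabla^jGf\|_{C^\eps}\lesssim\kappa^j\|f\|_*$.
\item If $f$ has frequency $\la$, then $e=Gf-\Op(\jq|\xi|_q)f$ satisfies
\[
\|e\|+\la^{-\frac d2}\|e\|_{L^\infty}\lesssim(1+\|\eta\|_{C^{2+\eps}})\|f\|.
\]
\item If $\eta$ has spectrum in $|\xi|\le4\kappa$ and $f$ in $|\xi|\le\rho$, then
\[
\|1_{|D|>2\rho}Gf\|_{H^{-1/2}}\lesssim(\kappa/\rho)^N\|f\|_{H^{1/2}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is \cite[Theorem 3.12]{ABZ3}, whose proof is the same on $\T^d$. For the rest we use the coordinate $z=y-\eta(x)$. The harmonic extension $\phi$ of $f$ satisfies $\|\nabla\phi\|_{L^2}\lesssim\|f\|_{H^{1/2}}$ and, for $-h/2<z<0$,
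\[
\dv(A\nabla\phi)=0,\qquad A=\begin{pmatrix}\mathrm{Id}&-q\\-q^T&\jq^2\end{pmatrix}\in C^{\half+\delta}.
\]
The function $Gf$ is the last component of $A\nabla\phi$ at $z=0$. We recall the Schauder estimate \cite[Section 8.11]{GT}. If $\dv(A\nabla\phi)=\dv F_1+F_2$ in a half-ball $D_\rho$, $\rho\lesssim1$, and $\phi=f$ on its flat side, then
\begin{equation}\label{schauder}
|\nabla\phi|_{\alpha,\rho/2}\lesssim\rho^{-\frac{d+1}2}\|\nabla\phi\|_{L^2(D_\rho)}+|\nabla f|_{\alpha,\rho}+|F_1|_{\alpha,\rho}+\rho\|F_2\|_{L^\infty(D_\rho)},
\end{equation}
where $|F|_{\alpha,\rho}=\sup|F|+\rho^\alpha[F]_{C^\alpha}$ on $D_\rho$.

(b) The first bound is \eqref{schauder} with $\rho\approx1$. For the second we may assume that $\eta-\eta'$ is small in $C^{1+\eps}$. Map one domain to the other by a vertical displacement supported near the surface. This changes $A$ by $O(\|\eta-\eta'\|_{C^{1+\eps}})$ in $C^\eps$. Now apply the energy estimate and \eqref{schauder} to the difference of the two extensions. The third bound follows by induction on $j$, differentiating the equation in $x$.

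(c) For $\la=1$ use (a) and (b). Otherwise let $\alpha_0=\jq^{-2}(\jq|\xi|_q+iq\cdot\xi)$, and let $\vartheta(z)$ be a cutoff to $z>-h/4$ which equals $1$ near $0$. Set
\[
\phi_0=\vartheta\Op(e^{z\alpha_0})f,\qquad Y=\vartheta A\Op\big((i\xi,\alpha_0)e^{z\alpha_0}\big)f.
\]
The last component of $Y$ at $z=0$ is $\Op(\jq|\xi|_q)f$. Since $(i\xi,\alpha_0)\cdot A(i\xi,\alpha_0)=0$, every term in $F_1=A\nabla\phi_0-Y$ and $F_2=\dv Y$ has a derivative on $q$ or on $\vartheta$. Hence
\[
|F_1|+\la^{-1}|F_2|\lesssim be^{c\la z}\,(\la^d\langle\la\cdot\rangle^{-N}*|f|),\qquad b=1+\|\eta\|_{C^{2+\eps}}.
\]
The same bound holds for the scaled $C^\eps$ norm of $F_1$ on half-balls of radius $\approx\la^{-1}$. The energy estimate and Hardy's inequality give
\[
\|\nabla(\phi-\phi_0)\|_{L^2}\lesssim\|F_1\|_{L^2}+\|zF_2\|_{L^2}\lesssim b\la^{-\half}\|f\|.
\]
Apply \eqref{schauder} to $\phi-\phi_0$ with $\rho\approx\la^{-1}$, and take the $L^2$ and $L^\infty$ norms with respect to the center.

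(d) We may assume $\kappa\ll\rho$. Let $\Pi_a=1_{|D_x|>a}$ with $a\ge\rho$. Test the equation against $\vartheta^2\Pi_a\phi$, which vanishes at $z=0$. As $A$ has spectrum in $|\xi|\le8\kappa$, we obtain
\[
\|\vartheta\nabla\Pi_a\phi\|_{L^2}\lesssim\|\vartheta\nabla(\Pi_{a-8\kappa}-\Pi_a)\phi\|_{L^2}+\rho^{-1}\|\vartheta'\nabla\Pi_a\phi\|_{L^2}.
\]
Choosing the best level between $a+8\kappa$ and $a+\rho/4N$ gives
\[
\|\vartheta\nabla\Pi_{a+\rho/4N}\phi\|_{L^2}\lesssim(\kappa/\rho)^\half\|\nabla\Pi_a\phi\|_{L^2(\operatorname{supp}\vartheta)}.
\]
Iterate this $2N$ times with nested cutoffs. Finally write $\langle Gf,f'\rangle=\int A\nabla\phi\cdot\nabla(\vartheta e^{z|D|}f')$ for $f'$ with spectrum in $|\xi|>2\rho$.
\end{proof}

From \eqref{ww} and parts (a) and (b) we obtain
\begin{equation}\label{ut}
\|\D_tu\|_{s_0-\frac32}\lesssim1,\qquad\|\D_t\eta\|_{C^{\half+\delta}}+\|\D_t\psi\|_{L^\infty}\lesssim\BB.
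\end{equation}
For $\kappa\ge\underline\la/2$ we also obtain
\begin{equation}\label{coef}
\begin{gathered}
\|\nabla^j(q_\kappa,B_\kappa,V_\kappa)\|_{C^\eps}\lesssim\kappa^j,\quad
\|q_\kappa\|_{C^{1+\eps}}\lesssim\min(\kappa^\half,\BB),\quad
\|(B_\kappa,V_\kappa)\|_{C^{1+\eps}}\lesssim\kappa^\half\BB,\\
\kappa^{-\half}|\D_tq_\kappa|+\kappa^{-1-\eps}|\D_tB_\kappa|+\la|q_\kappa-q|+\la^\half|(B_\kappa-B,V_\kappa-V)|\lesssim\BB.
\end{gathered}
\end{equation}
The third bound follows by interpolating the first, for large $j$, with $\|(B_\kappa,V_\kappa)\|_{C^{1/2+\delta}}\lesssim\BB$. The second line uses \eqref{ut} and the difference bound in (b).

Let $a^\pm=\pm|\xi|_q^{3/2}+V\cdot\xi$. For $v$ of frequency $\la$ define
\[
\|v\|_{X_\la}=\la^{-\eps}\|v\|_{L^\infty L^2}+\|\BB v\|_{L^2L^2}+\la^{-\half}\|(\D_t+i\Op(a^+))v\|_{L^2L^2}.
\]
By \eqref{coef}, replacing $(q,V)$ by $(q_\kappa,V_\kappa)$ with $\kappa\ge\underline\la/2$ gives an equivalent norm. We write $v^+=v$ and $v^-=\bar v$. The latter solves the corresponding equation with $a^-$.

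\section{Strichartz estimates}\label{s:str}

Let $p$ be as in Theorem~\ref{t:main}, and let $\frac2p+\frac d{\bar p}=\frac d2$. We begin with the estimate for $C^2$ symbols, which is essentially contained in \cite{KoT,Ai}.

\begin{lemma}\label{l:c2}
Let $a(t)\in\Sigma_\la(\la^{3/2})$ be a real symbol on $\R^d$, continuous in $t$, with $\nabla_x^2a\in\Sigma_\la(\la^{3/2}b(t)^2)$. Assume that $b\ge1$ and $\int_Ib^2\le c\la^{-1/2}$ with $c$ small. Let $\Pi\in\Sigma_\la(1)$ be a Fourier multiplier, and suppose that $\nabla_\xi^2a\gtrsim\la^{-1/2}\mathrm{Id}$ on a neighborhood of its support of width $\approx\la$. Then
\[
\|\Pi z\|_{L^p(I;L^{\bar p})}\lesssim\la^{\frac1{2p}}\big(\|z\|_{L^\infty(I;L^2)}+\|(\D_t+i\Op(a))z\|_{L^1(I;L^2)}\big).
\]
\end{lemma}

\begin{proof}
By interpolation, $\nabla_xa\in\Sigma_\la(\la^{3/2}b)$. We mollify $a$ in $x$ at scale $\la^{-1/2}$ and pass to the Weyl quantization. The errors are $O(\la^{1/2}b^2)$ on $L^2$, which is acceptable. Let $S(t,t')$ be the resulting unitary flow. We may assume that $\Pi$ is supported in a ball $\mathsf B$ whose radius is a small multiple of $\la$. By the $TT^*$ argument \cite{KT} and Duhamel's formula, it suffices to prove
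\[
\|S(t'+\tau,t')\Pi^*\|_{L^1\to L^\infty}\lesssim\ell^{-d},\qquad\ell=|\tau|^\half\la^{-\frac14}.
\]
For $\ell\la\le1$ this is Bernstein's inequality, after composing with $\Pi$ on the left, which is all that $TT^*$ requires. Otherwise take $\tau>0$, the other case being symmetric, and rescale to $\tilde a=\tau a(t'+\tau t,\ell x,\xi/\ell)$. Since $\la^{-1}\le\ell\le\la^{-1/2}$, all derivatives of $\tilde a$ in $(x,\xi)$ of order at least two are bounded in $L^1([0,1];L^\infty)$. Moreover $\tilde a_{xx}$ and $\tilde a_{x\xi}$ are $O(c)$ in that norm.

For such symbols, \cite{MMT} shows that the FBI transform conjugates the flow to an operator whose kernel decays rapidly away from the graph of the Hamilton flow $(y,\xi)\mapsto(y^1,\xi^1)$. The smallness assumed there holds after cutting $[0,1]$ into boundedly many pieces. The rescaled kernel at $(x,x')$ is therefore bounded by
\[
\iint\langle x-y^1(y,\xi)\rangle^{-N}\langle y-x'\rangle^{-N}\langle\operatorname{dist}(\xi,\ell\mathsf B)\rangle^{-N}\,dy\,d\xi.
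\]
The region where $\xi$ lies outside the double of $\ell\mathsf B$ contributes $O(1)$. Trajectories starting inside it move by $O(c\ell\la)$ in frequency, so $\D_\xi y^1=\int_0^1\tilde a_{\xi\xi}\,dt+O(c)$ has uniformly positive symmetric part. Thus $\xi\mapsto y^1$ is bilipschitz on this ball, which also contributes $O(1)$.
\end{proof}

\begin{proposition}\label{p:str}
If $v$ has frequency $\la$, then $\|v\|_{L^pL^\infty}\lesssim\la^{\frac d2-\frac1p+\eps}\|v\|_{X_\la}$.
\end{proposition}

\begin{proof}
We may take $\la$ large. Only pointwise bounds on the coefficients will be used, so the periodic case reduces to $\R^d$ on multiplying $v$ by a Schwartz function with small spectrum. Let $f=(\D_t+i\Op(a^+))v$, and normalize $\|v\|_{L^\infty L^2}+\la^{-1/2}\|f\|_{L^2L^2}=1$. Put $b=\BB+\la^{-1/2}\|f\|$, and cut $I_0$ into $O(\la^{1/2})$ intervals $I$ with $\int_Ib^2\le c\la^{-1/2}$. By summation and Bernstein's inequality, it suffices to show that $\|v\|_{L^p(I;L^{\bar p})}\lesssim\la^{1/(2p)}$.

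\

\emph{Step 1. Coordinates.} We follow the normal trajectories of the graphs of $\eta^\nu$ as $\nu$ increases from $1$ to $\la$. Define $X=X(\nu,t,y)$ by
\[
\D_\nu X=-(n_\nu q_\nu)(t,X),\qquad X|_{\nu=1}=y,\qquad n_\nu=\langle q_\nu\rangle^{-2}\D_\nu\eta^\nu.
\]
By \eqref{hyp} and \eqref{ut},
\[
|\nabla^jn_\nu|\lesssim\nu^{j-1}\min(\nu^{-\frac32},\nu^{-2-\delta}\BB),\qquad
|\nabla^j\D_tn_\nu|\lesssim\nu^{j-1}\min(\nu^{-\delta},\nu^{-\half}\BB),
\]
and likewise for $n_\nu q_\nu$. Gronwall's inequality shows that $X$ is bilipschitz in $y$, with
\[
|\nabla^j(X',X_t)|\lesssim\nu^j,\qquad|X''|\lesssim\min(\nu^\half,\BB),\qquad|X_t'|\lesssim\nu^\half\BB.
\]
Let $\mathbf X=(X,\eta^\nu(t,X))$, $\tilde g_{ij}=\D_i\mathbf X\cdot\D_j\mathbf X$ and $\beta_i=\D_t\mathbf X\cdot\D_i\mathbf X$. The vector $\D_\nu\mathbf X=n_\nu(-q_\nu,1)$ is normal to the graph, so
\[
\D_\nu\tilde g=-2n_\nu X'^T\nabla^2\eta^\nu X',\qquad
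\D_\nu\beta=X'^T(\eta_t^\nu\nabla n_\nu-n_\nu\nabla\eta^\nu_t-2n_\nu\nabla^2\eta^\nu X_t).
\]
Hence $|\nabla^2\D_\nu\tilde g|\lesssim\nu^{-1-\delta}\BB^2$ and $|\nabla\D_\nu\beta|\lesssim\nu^{-1-\delta}\BB$. From now on $\nu=\la$. Then $\tilde g^{\pm1}$ and $\beta$ are bounded, and
\begin{equation}\label{metric}
|\nabla\tilde g|\lesssim\min(\la^\half,\BB),\qquad|\nabla^2\tilde g|\lesssim\BB^2,\qquad|\D_t\tilde g|\lesssim\la^\half\BB,\qquad|\nabla\beta|\lesssim\BB.
\end{equation}

Let $\tilde v=v\circ X$ and $\tilde\psi=\psi^\la\circ X$. We have $gV=\nabla\psi-\eta_tq$ and $\beta=X'^T(g_\la X_t+\eta_t^\la q_\la)$, where $g_\la=\mathrm{Id}+q_\la\otimes q_\la$. Thus the new transport field is
\[
X'^{-1}(V-X_t)=\tilde g^{-1}(\nabla\tilde\psi-\beta)+O(\la^{-\half}\BB).
\]
Write $|\xi|_{\tilde g}^2=\xi\cdot\tilde g^{-1}\xi$. By \eqref{cov},
\begin{equation}\label{neweq}
\big\|(\D_t+i\Op(\tilde a))\tilde v\big\|\lesssim\la^\half b,\qquad
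\tilde a=|\xi|_{\tilde g}^{\frac32}+\tilde g^{-1}(\nabla\tilde\psi-S_{\sqrt\la}\beta)\cdot\xi.
\end{equation}

\

\emph{Step 2. Removing the gradient.} We have $|\nabla\tilde\psi|\lesssim1$ and
\[
\|\tilde\psi\|_{C^{3/2}}+\la^{-\half}|\nabla^2\tilde\psi|+|\D_t\tilde\psi|\lesssim\BB.
\]
Let $t_0$ minimize $\BB$ on $I$. Set $\psi_0=S_{\nu_0}\tilde\psi(t_0)$ with $\nu_0^{3/2}=\la^{1/2}\BB(t_0)$, and $\phi=\tilde\psi-\psi_0$. On $I$,
\[
|\phi|\lesssim\int_I\BB+\nu_0^{-\frac32}\BB(t_0)\lesssim\la^{-\half},\qquad
|\nabla^3\psi_0|\lesssim\la^\half\BB^2,\qquad|\nabla^2\psi_0|\lesssim\la^{\frac14}\BB.
\]
Together with \eqref{metric}, this shows that $a=\tilde a-\tilde g^{-1}\nabla\phi\cdot\xi$ satisfies the hypotheses of Lemma~\ref{l:c2}.

Let $e=\exp(\frac{2i}3\phi|\xi|_{\tilde g}^{1/2})$, cut off to a wide annulus $|\xi|\approx\la$. We take the cutoffs in $a$, $\tilde a$ and $\Pi$ to be wider still. Then $e\in\Sigma_\la(1)$, $\nabla_ye\in\Sigma_\la(\la^{1/2})$, $\nabla_y^2e\in\Sigma_\la(\la\BB^2)$, and
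\[
\D_te,\quad\nabla_\xi a\cdot\nabla_ye-i(\tilde a-a)e\ \in\ \Sigma_\la(\la^\half\BB).
\]
Apply \eqref{comp} to $\Op(a)\Op(e)$ with $k=2$, and to $\Op(e)\Op(\tilde a)$ with $k=1$. This gives
\[
(\D_t+i\Op(a))\Op(e)=\Op(e)(\D_t+i\Op(\tilde a))+O_\la(\la^\half\BB^2).
\]
By \eqref{neweq} and Lemma~\ref{l:c2}, $z=\Op(e)\tilde v$ satisfies $\|\Pi z\|_{L^p(I;L^{\bar p})}\lesssim\la^{1/(2p)}$. Finally, \eqref{comp} and \eqref{cov} give $\tilde v=\Op(\bar e)\Pi z+O_\la(\la^{-1/2})\tilde v$, and the last term can be absorbed.
\end{proof}

\section{Trilinear estimates for resonant waves}\label{s:tri}

In this section and the next,
\begin{equation}\label{freqs}
\mu=\la_1\le\la_2\le\la_3=\la,\qquad\underline\la/2\le\kappa\lesssim\la,
\end{equation}
and $q,B,V$ stand for $q_\kappa,B_\kappa,V_\kappa$. Given signs $\iota_j$, put
\[
\tau_j=\iota_j|\xi_j|_q^\half,\qquad\Omega=\tau_1^3+\tau_2^3+\tau_3^3,\qquad\mathbf c_j=\nabla_{\xi_j}\tau_j^3.
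\]
For $\mu\ge2$, we call a triple with $|\xi_j|\approx\la_j$ resonant if $\xi_1+\xi_2+\xi_3=0$ and $|\Omega|\le c\mu\la^{1/2}$, where $c$ is small. This forces $\la_2\approx\la$.

\begin{lemma}\label{l:trans}
There are no resonant triples if $d=1$. If $d\ge2$, resonant triples satisfy
\[
|\mathbf c_3-\mathbf c_2|\lesssim\mu\la^{-\half},\qquad|(\mathbf c_1-\mathbf c_2)\wedge(\mathbf c_3-\mathbf c_2)|\gtrsim\mu.
\]
\end{lemma}

\begin{proof}
After a linear change of variables, $q=0$. If $\mu\ll\la$ then $\iota_2=-\iota_3$, which gives the first bound. That bound is trivial if $\mu\approx\la$.

A collinear triple has lengths $a,b,a+b$, and so $|\Omega|\ge(a+b)^{3/2}-a^{3/2}-b^{3/2}\gtrsim\mu\la^{1/2}$. Since $\Omega$ is $O(\la^{1/2})$-Lipschitz, in a resonant triple $\xi_1$ is at distance $\gtrsim\mu$ from $\R\xi_2$. Thus $d\ge2$ and $|\xi_1\wedge\xi_2|\gtrsim\mu\la$. As $\mathbf c_j=\frac32\xi_j/\tau_j$,
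\[
|(\mathbf c_1-\mathbf c_2)\wedge(\mathbf c_3-\mathbf c_2)|=\frac94|\xi_1\wedge\xi_2|\frac{|\tau_1+\tau_2+\tau_3|}{|\tau_1\tau_2\tau_3|}.
\]
The quotient is $\gtrsim\la^{-1}$, because $\Omega-3\tau_1\tau_2\tau_3=(\tau_1+\tau_2+\tau_3)\,O(\la)$ and $|\Omega|\ll|\tau_1\tau_2\tau_3|$.
\end{proof}

The next lemma is Guth's argument \cite{G}, with tubes replaced by continuity equations.

\begin{lemma}\label{l:lw}
Let $E_1,E_2,E_3\in\R^n$ be bounded vectors with $|E_1\wedge E_2\wedge E_3|\gtrsim1$, and let $L\ge1$. Suppose that $0\le\rho_j\in L^1(\R^n)$ and
\[
E_j\cdot\nabla\rho_j+\dv\mathbf j_j=\varsigma_j,\qquad|\mathbf j_j|\lesssim L^{-1}\rho_j,
\]
where the $\varsigma_j$ are finite measures. Let $W(z)=\langle z\rangle^{-n-1}$. Then for every integer $k\ge1$,
\[
\int\prod_{j=1}^3\big((\rho_j+|\varsigma_j|)*W\big)^\half\lesssim_k\prod_{j=1}^3\big(L^{-k}\|\rho_j\|_{L^1}+|\varsigma_j|(\R^n)\big)^\half.
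\]
\end{lemma}

\begin{proof}
We may take the $E_j$ to be coordinate vectors. Set
\[
W_R=W(\cdot/R),\qquad F_j^R=(R^{-1}\rho_j+|\varsigma_j|)*W_R,\qquad\Psi(R)=R^{-n}\int\prod(F_j^R)^\half.
\]
The left side is $\Psi(1)$, and H\"older's inequality bounds $\Psi(L^k)$ by the right side. So it suffices to show that $\Psi(R)\lesssim\Psi(LR)$.

The equation gives $|\D_j(\rho_j*W_R)|\lesssim H_j:=((LR)^{-1}\rho_j+|\varsigma_j|)*W_R$. Fix a cube $\mathcal C$ of side $LR$. On $\mathcal C$ we then have
\[
F_j^R\lesssim\bar H_j:=R^{-1}\int H_j\,dz_j,
\]
where the integral is taken across $\mathcal C$. The function $\bar H_j$ is independent of $z_j$ and essentially constant at scale $R$. Sample it on a grid of mesh $\approx R$. Apply the discrete Loomis-Whitney inequality in $z_1,z_2,z_3$, and the inclusion $\ell^2\cdot\ell^2\cdot\ell^2\subset\ell^1$ in the other variables. We obtain
\[
R^{-n}\int_{\mathcal C}\prod\bar H_j^\half\lesssim\prod\Big(R^{-n}\int_{\mathcal C}H_j\Big)^\half\lesssim\prod\inf_{\mathcal C}(F_j^{LR})^\half.
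\]
The last step holds because $R^{-n}1_{\mathcal C}*W_R\lesssim W_{LR}(\cdot-z)$ for $z\in\mathcal C$. Now sum over $\mathcal C$.
\end{proof}

\begin{proposition}\label{p:res}
Let $m(q,\xi)\in\Sigma(1)$ be supported where $(\xi_1,\xi_2,-\xi_1-\xi_2)$ is resonant. If $v_j$ has frequency $\la_j$, then
\[
\Big|\int T_m(v_1^{\iota_1},v_2^{\iota_2},v_3^{\iota_3})\,dt\Big|\lesssim\la\mu^{\frac d2-2+C\eps}\prod\|v_j\|_{X_{\la_j}}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Reductions.} For $\mu\le\la^{\half+\eps}$ the bound follows from \eqref{bern}, with $v_1$ in $L^\infty_t$ and $v_2,v_3$ in $L^2_t$. So let $\mu>\la^{\half+\eps}$, in which case factors $\la^{C\eps}$ are harmless, and let $\la$ be large. We rename $v_j^{\iota_j}$ as $v_j$, and set $a_j=a^{\iota_j}$ and $f_j=(\D_t+i\Op(a_j))v_j$. Normalize $\|v_j\|_{L^\infty L^2}+\la^{-1/2}\|f_j\|_{L^2L^2}=1$, and put
\[
b=\BB+\la^{-\half}\sum\|f_j\|,\qquad\theta=\mu/\la,\qquad\varrho=\la^{-\eps}\mu.
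\]

Errors of size $\mu^{d/2}/\varrho$ are acceptable. In the periodic case, multiply each $v_j$ by a fixed Schwartz function $\vartheta$ with small spectrum and $\int\vartheta^3\ne0$. By \eqref{comp} this changes $T_m$ by a constant factor and an acceptable error, so we may work on $\R^d$. We also multiply $m$ by $\chi((\xi_1+\xi_2+\xi_3)/\varrho)$. This amounts to mollifying $m$ in $x$ at scale $\varrho^{-1}$, so the error is again acceptable.

We will use the local conservation of mass. Suppose that $(\D_t+i\Op(a_j))z=f$, and that the spectrum of $z$ lies within $O(\rho)$ of $\xi_0$, where $\rho\lesssim\la_j$. Let $\mathbf j$ be the bilinear operator in $(z,\bar z)$ with symbol $\int_0^1\nabla_\xi a_j(x,\xi'+t(\xi-\xi'))\,dt$. Since $\nabla_x\nabla_\xi a_j\in\Sigma_{\la_j}(\la^{1/2}\BB)$,
\begin{equation}\label{mass}
\begin{gathered}
\big\|\D_t|z|^2+\dv\mathbf j\big\|_{L^1}\lesssim\|f\|\|z\|+\la^\half\BB\|z\|^2,\\
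\big|\mathbf j-\nabla_\xi a_j(x,\xi_0)|z|^2\big|\lesssim\rho\la_j^{-\half}\,\mathsf w_\rho*|z|^2,\qquad\mathsf w_\rho(x)=\rho^d\langle\rho x\rangle^{-d-3}.
\end{gathered}
\end{equation}

\

\emph{Step 2. The fast wave crosses the slow one.} We claim that
\begin{equation}\label{inter}
\int\mathcal I(t)\,dt\lesssim\theta,\qquad\mathcal I(t):=\iint\Big\langle\frac{x-y}\theta\Big\rangle^{-2}|v_1(x)|^2|v_2(y)|^2\,dx\,dy.
\end{equation}
This is trivial unless $\theta\ll1$. In that case split $v_2$ into boundedly many pieces, each with spectrum within $c'\la$ of a point $\xi_0$, where $c'$ is small. Let $e=\iota_2\xi_0/|\xi_0|$. By homogeneity $e\cdot\nabla_\xi a_2(x,\xi_0)\gtrsim\la^{1/2}$. As in \cite{PV}, we differentiate the bounded functional
\[
\iint\arctan\big(e\cdot(y-x)/\theta\big)|v_1(x)|^2|v_2(y)|^2\,dx\,dy,
\]
using \eqref{mass}. Since $\theta\mu\ge1$, the weight $\langle e\cdot(y-x)/\theta\rangle^{-2}$ is stable under convolution with $\mathsf w_\mu$ and $\mathsf w_{c'\la}$. The flux of $v_1$ and the error in the flux of $v_2$ therefore have relative size $O(\theta^{1/2}+c')$. So the derivative is at least $c\la^{1/2}\theta^{-1}\mathcal I-C\la^{1/2}b$, and \eqref{inter} follows.

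\

\emph{Step 3. Localization.} Let $\beta=\varrho\la^{-3/2}$. Cut $I_0$ into $O(\beta^{-1})$ intervals $I$ with $\int_Ib=\beta$, except that the last may have a smaller integral. Put $\ell=\la^{1/2}|I|\le\theta$. By \eqref{bern}, the intervals with $\ell\varrho<1$ contribute at most $\mu^{d/2}\la\varrho^{-2}$ in total, which is acceptable.

Fix $I$ with $\ell\varrho\ge1$, and tile $\R^d$ by cubes $Q$ of side $\ell$ and center $x_Q$. By \eqref{coef},
\begin{equation}\label{osc}
\operatorname*{osc}_{I\times3Q}q\lesssim\la^\half\int_I\BB+\ell\min_I\BB\lesssim\varrho/\la.
\end{equation}
Let $\chi_Q=\langle(x-x_Q)/\ell\rangle^{-2d}$. Let $P_{\mathfrak c}$ be a smooth partition of frequency space into cubes $\mathfrak c$ of side $\varrho$. Write
\[
\|z\|_I=\|z\|_{L^\infty(I;L^2)}+\|(\D_t+i\Op(a_j))z\|_{L^1(I;L^2)}.
\]
We have the commutator bounds
\[
\|[\Op(a_j),\chi_Q]z\|\lesssim|I|^{-1}\|\chi_Qz\|,\qquad
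\sum_{\mathfrak c}\|[\Op(a_j),P_{\mathfrak c}]z\|^2\lesssim(\BB/\beta)^2\|z\|^2.
\]
The first is read off from the kernel. For the second, expand $a_j$ in a Fourier series in $\xi$ and split the coefficients at frequency $\varrho$. The high parts are $O(\BB/\beta)$ in $L^\infty$. The low parts have commutators of that size and couple only neighboring cubes. The energy inequality now gives, for any $t_I\in I$,
\begin{equation}\label{pieces}
\Big(\sum_{\mathfrak c}\|P_{\mathfrak c}\chi_Qv_j\|_I^2\Big)^\half\lesssim\|\chi_Qv_j\|_I\lesssim\|\chi_Qv_j(t_I)\|+\|\chi_Qf_j\|_{L^1(I;L^2)}.
\end{equation}

In the part of $T_m$ where $x\in Q$, substitute $v_j=\sum_{\mathfrak c_j}\chi_Q^{-1}z_j$ with $z_j=P_{\mathfrak c_j}\chi_Qv_j$. Multiplication by the polynomial $\chi_Q^{-1}$ does not enlarge spectra. So a triple of cubes contributes only if it lies within $O(\varrho)$ of a triple which is resonant at some point of $I\times Q$. Let $\mathbf c_j$ be the constant velocities of that resonant triple. The symbol is smooth at scale $\varrho\ge\ell^{-1}$, so the contribution of these cubes is bounded by the left side of
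\begin{equation}\label{local}
\int_{I\times Q}\prod(\mathsf w_\varrho*|z_j|^2)^\half\lesssim\mu^{\frac{d-3}2}\prod\|z_j\|_I.
\end{equation}

\

\emph{Step 4. Proof of \eqref{local}.} Write the flux of $z_j$ as $\mathbf c_j|z_j|^2+\mathbf j'$. We use \eqref{mass}, \eqref{osc} and $|V|\lesssim1\le\varrho\la^{-1/2}$. They show that $|\mathbf j'|/(\mathsf w_\varrho*|z_j|^2)$ is $O(\varrho\la_j^{-1/2})$ on $I\times3Q$, and $O(\la^{1/2})$ everywhere. Let $\vartheta$ be a cutoff to $2Q$ which equals $1$ on $Q$, and set
\[
\rho_j=1_I\vartheta\,\mathsf w_\varrho*|z_j|^2,\qquad\mathbf j_j=1_I\vartheta\,\mathsf w_\varrho*(1_{3Q}\mathbf j').
\]
Since $\mathsf w_\varrho*\mathsf w_\varrho\lesssim\mathsf w_\varrho$, we have $|\mathbf j_j|\lesssim\varrho\la_j^{-1/2}\rho_j$. The measure
\[
\varsigma_j=(\D_t+\mathbf c_j\cdot\nabla)\rho_j+\dv\mathbf j_j
\]
has total variation $O(\|z_j\|_I^2)$. Indeed, the terms coming from $\nabla\vartheta$ and from the part of $\mathbf j'$ outside $3Q$ carry a factor $\la^{1/2}/\ell=|I|^{-1}$, because $|\nabla\mathsf w_\varrho(x)|\lesssim|x|^{-1}\mathsf w_\varrho(x)$.

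Let $t_1=(\varrho\la^{1/2})^{-1}$ and $t_2=t_3=t_1/\theta$. Multiply the $j$-th equation by $t_j$, and use the coordinates $t'=t/t_2$, $x'=\varrho(x-\mathbf c_2t)$. The transport directions become
\[
E_1=\big(\theta,\la^{-\half}(\mathbf c_1-\mathbf c_2)\big),\qquad E_2=(1,0),\qquad E_3=\big(1,\la^\half\mu^{-1}(\mathbf c_3-\mathbf c_2)\big),
\]
and the fluxes become $O(\la^{-\eps}\rho_j)$. By Lemma~\ref{l:trans}, Lemma~\ref{l:lw} applies with $L=\la^\eps$. We take $k\ge2/\eps$, so that $L^{-k}|I|\le t_j$.

On $I\times Q$ the function $\rho_2$ is essentially constant at unit scale in $x'$. Integrating its equation over a unit time in $t'$ therefore gives $\rho_2\lesssim(\rho_2+t_2|\varsigma_2|)*W$ there. Use this bound for $\rho_2$, and Cauchy-Schwarz on unit cubes for $\rho_1$ and $\rho_3$. Since $dt\,dx=t_2\varrho^{-d}dt'dx'$, the lemma gives
\[
\int_{I\times Q}\prod\rho_j^\half\,dt\,dx\lesssim t_2\varrho^{-d}\prod\big(t_jt_2^{-1}\varrho^d\|z_j\|_I^2\big)^\half=\varrho^{\frac d2-1}\mu^{-\half}\prod\|z_j\|_I.
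\]
As $d\ge2$, this proves \eqref{local}.

\

\emph{Step 5. Summation.} There are $O(\la^{d\eps})$ choices of $\mathfrak c_1$. For each of them, $\mathfrak c_2$ and $\mathfrak c_3$ determine each other up to $O(1)$ choices. Let $t_I$ minimize $\mathcal I$ on $I$. We sum \eqref{local} using \eqref{pieces}, the bound $\sum_Q\chi_Q(x)^2\chi_Q(y)^2\lesssim\langle(x-y)/\theta\rangle^{-2}$, and $\|f_j\|_{L^1(I;L^2)}\le\la^{1/2}\beta\le1$. The interval $I$ then contributes at most
\[
\la^{d\eps}\mu^{\frac{d-3}2}\big(\mathcal I(t_I)^\half+\la^\half\beta\big).
\]
Except for the last interval, $|I|^{-1}\le\beta^{-2}\int_Ib^2$. By Cauchy-Schwarz and \eqref{inter},
\[
\sum_I\mathcal I(t_I)^\half\lesssim1+\theta^\half\beta^{-1}\lesssim\la^{1+\eps}\mu^{-\half}.
\]
The remaining terms add up to $O(\la^{1/2})$, which is smaller.
\end{proof}

\section{The third variation of the energy}\label{s:cubic}

For a variation $U=(\zeta,\varphi)$ of $(\eta,\psi)$, let $w=\varphi-B\zeta$. By the shape derivative formula \cite{L,ABZ1}, the variation of $G(\eta)\psi$ is $Gw-\dv(V\zeta)$. With $K=\jq^{-1}g^{-1}$, it follows that
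\begin{equation}\label{d2}
D^2\EE[U_1,U_2]=\int w_1Gw_2+K\nabla\zeta_1\cdot\nabla\zeta_2+\zeta_1V\cdot\nabla w_2+\zeta_2V\cdot\nabla w_1+(1+V\cdot\nabla B)\zeta_1\zeta_2.
\end{equation}
Put $\gamma=q\cdot\nabla B-\dv V$ and $\tilde G=G+q\cdot\nabla$. The variations of $B$ and $V$ are
\[
\dot B=\jq^{-2}(\tilde Gw+\gamma\zeta),\qquad\dot V=\nabla w+\zeta\nabla B-\dot Bq.
\]
For fixed $f,f'$, the variation of $\int fGf'$ is $\int\zeta\QQ(f,f')$, where
\[
\QQ(f,f')=\nabla f\cdot\nabla f'-\jq^{-2}\tilde Gf\,\tilde Gf'.
\]
Differentiating \eqref{d2} and integrating by parts once, we obtain
\begin{equation}\label{d3}
\begin{aligned}
D^3\EE[U_1,U_2,U_3]={}&\int\sum_{\rm cyc}\Big(\zeta_1\QQ(w_2,w_3)-\jq^{-3}(q\cdot\nabla\zeta_1)(\nabla\zeta_2,\nabla\zeta_3)_q\Big)\\
&+\int\sum_{\rm cyc}\zeta_1\zeta_2\big(\nabla B\cdot\nabla w_3-\jq^{-2}\gamma\tilde Gw_3\big)+\int\big(|\nabla B|^2-\jq^{-2}\gamma^2\big)\zeta_1\zeta_2\zeta_3.
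\end{aligned}
\end{equation}

Let $U$ be real, with spectrum in the support of $P_\la$. Set $|U|_p=\la^{1/4}\|\zeta\|_{L^p}+\la^{-1/4}\|\varphi\|_{L^p}$. Let $w^\flat=\varphi-(S_{\la/8}B_{\underline\la})\zeta$, with $w^\flat=\varphi$ if $\la<8$. Let $\tilde P_\la$ be a slight even enlargement of $P_\la$ which is the identity on $\zeta$ and $w^\flat$. With $q=q_{\underline\la}$, define
\begin{gather*}
v[U]=\tilde P_\la\big(\Op(\jq^{-1}|\xi|_q^{\frac14})\zeta+i\Op(|\xi|_q^{-\frac14})w^\flat\big),\\
\|U\|_{X_\la}=\|v[U]\|_{X_\la}+\la^{-\eps}\big\||U|_2\big\|_{L^\infty_t}+\big\|\BB|U|_2\big\|_{L^2_t}.
\end{gather*}
(The precise width of the annulus in the definition of frequency $\la$ plays no role.) By \eqref{comp},
\begin{equation}\label{invert}
\Op(\jq|\xi|_q^{-\frac14})\operatorname{Re}v[U]=(1+\mathcal R)\zeta,\qquad
\Op(|\xi|_q^{\frac14})\operatorname{Im}v[U]=(1+\mathcal R')w^\flat,
\end{equation}
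where $\mathcal R,\mathcal R'=O_\la(\min(\BB/\la,\la^{-1/2}))$.

\begin{proposition}\label{p:cubic}
Assume \eqref{freqs}, let $U_j$ have spectrum in the support of $P_{\la_j}$, and put
\[
\NN=\la^{\frac74}\la_2^{-\frac14}\mu^{\frac d2-\frac14+C\eps}.
\]
Then, for any permutation $(i,j,k)$ of $(1,2,3)$,
\begin{gather}
|D^3\EE(u^\kappa)[U_1,U_2,U_3]|\lesssim\big(\mu^{\frac34}\la^{\frac32}|U_i|_\infty+\BB\NN|U_i|_2\big)|U_j|_2|U_k|_2,\label{fixed}\\
\Big|\int D^3\EE(u^\kappa)[U_1,U_2,U_3]\,dt\Big|\lesssim\NN\prod\|U_j\|_{X_{\la_j}}.\label{integ}
\end{gather}
\end{proposition}

\begin{proof}
Call a term negligible if it is $O(\BB\NN\prod|U_j|_2)$ at each time. Such terms satisfy both bounds. For \eqref{integ}, place $U_1$ in $L^\infty_t$, and $\BB U_2$ and $U_3$ in $L^2_t$.

\

\emph{Step 1. Reduction to a symbol.} Fix $t$ and normalize $|U_j|_2=1$. By \eqref{coef}, $w_j-w_j^\flat=b_j\zeta_j$ with $|b_j|\lesssim\la_j^{-1/2}\BB$ and $\|b_j\|_{C^{1+\eps}}\lesssim\la^{1/2}\BB$. Hence Lemma~\ref{l:dn} gives
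\begin{gather*}
\|\zeta_j\|\lesssim\la_j^{-\frac14},\qquad\|(\nabla,G)w_j\|\lesssim\la\la_j^{\frac14},\\
\big\|(\nabla,G)w_j-\Op(i\xi,\jq|\xi|_q)w_j^\flat\big\|\lesssim\la^\half\BB\la_j^{-\frac14}.
\end{gather*}
For $j=1$ the same bounds hold in $L^\infty$ with an extra factor $\mu^{d/2+\eps}$. Also $|\nabla(B,V)|\lesssim\min(\la,\la^{1/2}\BB)$. Therefore the second line of \eqref{d3} is $O(\BB\la^2(\mu\la_2\la)^{-1/4}\mu^{d/2+\eps})$, which is negligible. The same bound holds for the error made in replacing, one factor at a time, $(\nabla,G)w_j$ by $\Op(i\xi,\jq|\xi|_q)w_j^\flat$ in the first line.

What remains is a sum of forms $T_m$ in the variables $\la_j^{1/4}\zeta_j$ and $\la_j^{-1/4}w_j^\flat$, with $m(q,\xi)\in\Sigma(\mu^{-1/4}\la^{5/2})$. In them, $\QQ(w_2,w_3)$ has the symbol
\begin{equation}\label{Qsym}
-(\xi_2,\xi_3)_q-|\xi_2|_q|\xi_3|_q-i\jq^{-1}\big(|\xi_2|_q\,q\cdot\xi_3+|\xi_3|_q\,q\cdot\xi_2\big).
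\end{equation}
Setting $\xi_3=-\xi_1-\xi_2$ changes $m$ by an element of $(\xi_1+\xi_2+\xi_3)\cdot\Sigma(\mu^{-1/4}\la^{3/2})$. This is negligible by \eqref{ibp} and \eqref{bern}.

The restricted symbols vanish unless $\la_2\approx\la$, and they belong to $\Sigma(\mu^{3/4}\la^{3/2})$. For $\zeta_1\QQ(w_2,w_3)$ this holds because the restriction of \eqref{Qsym} vanishes at $\xi_1=0$. For the other terms it is immediate. This proves \eqref{fixed}, and also \eqref{integ} when $\mu\lesssim1$. From now on $\mu$ is large.

\

\emph{Step 2. The symbol near the resonant set.} We express everything in terms of $v_j=v[U_j]$ using \eqref{invert}. The relative errors are $O(\BB/\mu)$, hence negligible. The symbol of the term in $(v_1^{\iota_1},v_2^{\iota_2},v_3^{\iota_3})$ is
\begin{equation}\label{msym}
m=\tfrac18|\tau_1\tau_2\tau_3|^{-\half}\big(\jq m'+im''\big),
\end{equation}
where
\[
m'=\sum_{\rm cyc}\tau_2\tau_3\big((\xi_2,\xi_3)_q+\tau_2^2\tau_3^2\big),\qquad
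m''=\sum_{\rm cyc}(q\cdot\xi_1)\big(\tau_1(\tau_2^3+\tau_3^3)+(\xi_2,\xi_3)_q\big).
\]
Since $\sum\xi_j=0$, we have $2(\xi_2,\xi_3)_q=\tau_1^4-\tau_2^4-\tau_3^4$. So the last factor in $m''$ equals $\tau_1\Omega-\half\sum\tau_j^4$, and
\[
m''=\Omega\sum_j\tau_j\,q\cdot\xi_j.
\]
The same substitution in $m'$ gives
\begin{equation}\label{mprime}
\begin{gathered}
m'=\tfrac12\tau_2\tau_3\big(\tau_1^4-(\tau_2^2-\tau_3^2)^2\big)+n\,(\Omega-\tau_1^3),\\
n=\tau_1^3-\tau_1\frac{(\tau_2-\tau_3)^2(\tau_2^2+\tau_3^2)+\tau_1^4}{2(\tau_2^2-\tau_2\tau_3+\tau_3^2)}.
\end{gathered}
\end{equation}
Here $n\in\Sigma(\mu^{1/2}\la)$ and $\tau_2^2-\tau_3^2\in\Sigma(\mu)$. Therefore
\[
m=m_0+m_1\Omega,\qquad m_0\in\Sigma(\mu^{\frac74}\la^\half),\qquad m_1\in\Sigma(\mu^{-\frac14}\la).
\]
If $\iota_2=\iota_3$ and $\mu\ll\la$, then $|\Omega|\approx\la^{3/2}$. In all other cases $\Omega\in\Sigma(\mu\la^{1/2})$. Either way, the part of $m_0$ where $|\Omega|\gtrsim\mu\la^{1/2}$ can be moved into $m_1\Omega$. The rest of $m_0$ satisfies \eqref{integ} by Proposition~\ref{p:res}.

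\

\emph{Step 3. Integration by parts in time.} In $m_1\Omega$ we may again regard $\Omega$ as a function of three independent frequencies. By \eqref{ibp} the error is negligible. Let $f_j=(\D_t+i\Op(a^{\iota_j}))v_j^{\iota_j}$. We have $\sum a^{\iota_j}(x,\xi_j)=\Omega+V\cdot\sum\xi_j$ and $|\D_tq|+|\nabla V|\lesssim\la^{1/2}\BB$. So \eqref{comp} and \eqref{ibp} give, up to negligible terms,
\[
\frac d{dt}T_{m_1}+iT_{m_1\Omega}=T_{m_1}(f_1,v_2^{\iota_2},v_3^{\iota_3})+T_{m_1}(v_1^{\iota_1},f_2,v_3^{\iota_3})+T_{m_1}(v_1^{\iota_1},v_2^{\iota_2},f_3).
\]
Integrate in time and use \eqref{bern}. The boundary terms and the right side are bounded by
\[
\mu^{\frac d2-\frac14}\la\,\big(\la^{3\eps}+\mu^\half\la^\eps+\mu^\eps\la^\half\big)\prod\|v_j\|_{X_{\la_j}},
\]
which proves \eqref{integ}.
\end{proof}

\section{Well-posedness}\label{s:lwp}

\subsection{The paradifferential flow}
For dyadic $\nu,\la$, put $\Lambda=\max(\nu,\la)$, and write $\nu\sim\la$ if $2^{-6}\le\nu/\la\le2^6$. Define a symmetric operator $\bA(t)$ by
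\[
\langle\bA U,Z\rangle=\sum_{\nu\sim\la}D^2\EE(u^{\underline\Lambda})[P_\nu U,P_\la Z],
\]
and set
\[
\bL=J\bA,\qquad\|U\|_{X^\sigma}=\|U\|_{L^\infty\HH^\sigma}+\|(\D_t-\bL)U\|_{L^2\HH^{\sigma-\half}}.
\]
The symplectic form $\Xi(U,Z)=\langle J^{-1}U,Z\rangle$ identifies $\HH^{-\half-\sigma}$ with the dual of $\HH^\sigma$. It satisfies $\Xi(\bL U,Z)+\Xi(U,\bL Z)=0$.

\begin{lemma}\label{l:L}
For every $\sigma\in\R$ the following hold.
\begin{enumerate}[(a)]
\item $\|\bL U\|_{\sigma-\frac32}\lesssim\|U\|_\sigma$ and $\langle\bA U,\langle D\rangle^{2\sigma}U\rangle\ge c\|U\|_{\sigma+\half}^2-C\|U\|_{\sigma-\frac14}^2$.
\item $\sum_\la\la^{2\sigma+\half}\|P_\la U\|_{X_\la}^2\lesssim\|U\|_{X^\sigma}^2$.
\item $\|\bL U\|_{X^{\sigma-3/2}}\lesssim\|U\|_{X^\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use \eqref{d2}, Lemma~\ref{l:dn}(c), and the bounds in \eqref{coef} that do not involve $\BB$. Up to terms whose order is lower by $\frac14$, the operator $\bA$ is the diagonal paradifferential operator with symbols $\xi\cdot K\xi$ and $\jq|\xi|_q$. These are positive, elliptic, and uniformly $C^{1/2}$ in $x$. The claims follow from the paradifferential calculus and G\aa rding's inequality \cite{Me}.

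(b) Bounded $\la$ are covered by (a). For large $\la$, use the variables $(\la^{1/4}\zeta,\la^{-1/4}\varphi)$. By \eqref{d2}, \eqref{coef} and Lemma~\ref{l:dn}(c), each operator $JD^2\EE(u^{\underline\Lambda})$ occurring in $P_\la\bL$ agrees, up to an $L^2$ error $O(\la^{1/2}\BB)$, with the operator whose symbol in $(\zeta,\varphi)$ is
\[
\begin{pmatrix}1&0\\B&1\end{pmatrix}
\begin{pmatrix}-iV\cdot\xi&\jq|\xi|_q\\-\jq^{-1}|\xi|_q^2&-iV\cdot\xi\end{pmatrix}
\begin{pmatrix}1&0\\-B&1\end{pmatrix}.
\]
Here the coefficients are those of $u^{\underline\la}$. By \eqref{comp}, this operator commutes with the dyadic projections up to errors of the same size. The symbol of $U\mapsto v[U]$ intertwines the matrix above with $-ia^+$. By \eqref{coef}, its time derivative and the composition errors are again $O(\la^{1/2}\BB)$. Hence
\[
\|(\D_t+i\Op(a^+))v[P_\la U]\|\lesssim|P_\la(\D_t-\bL)U|_2+\la^\half\BB\sum_{\nu\approx\la}|P_\nu U|_2.
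\]
Now square and sum. The $L^\infty_t$ terms are summable because of the factor $\la^{-\eps}$.

(c) We have
\begin{equation}\label{At}
\langle\D_t\bA\,U,Z\rangle=\sum_{\nu\sim\la}\sum_{\mu\le\underline\Lambda}D^3\EE(u^{\underline\Lambda})[P_\mu\D_tu,P_\nu U,P_\la Z].
\end{equation}
By \eqref{ut}, $|P_\mu\D_tu|_\infty\lesssim\mu^{-1/4}\BB$ and $|P_\mu\D_tu|_2\lesssim\mu^{1/4-d/2-\delta}$. So \eqref{fixed} gives $\|(\D_t\bL)U\|_{\sigma-2}\lesssim\BB\|U\|_\sigma$. Since $[\D_t-\bL,\bL]=\D_t\bL$, this proves (c).
\end{proof}

\begin{lemma}\label{l:source}
Let $\sigma\ge s_0$, and let $\eps$ be small depending on $\sigma$. Then $F=(\D_t-\bL)u$ satisfies, for some $c>0$,
\[
\|F\|_{\sigma-\half}\lesssim\BB(1+\|u\|_\sigma),\qquad
\Big|\int\Xi(F,Z)\,dt\Big|\lesssim|I_0|^c(1+\|u\|_{X^\sigma})\|Z\|_{X^{-\half-\sigma}}.
\]
If $U$ is a smooth solution of the linearized equation $\D_tU=JD^2\EE(u)U$, then $F=(\D_t-\bL)U$ satisfies
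\[
\|F\|_{-\frac34}\lesssim\BB\|U\|_{-\frac14},\qquad
\Big|\int\Xi(F,Z)\,dt\Big|\lesssim|I_0|^c\|U\|_{X^{-1/4}}\|Z\|_{X^{-1/4}}.
\]
\end{lemma}

\begin{proof}
For $\underline\Lambda/2\le\rho\le\infty$ let
\[
R^\rho_{\nu\la}(U,Z)=\big(D^2\EE(u^\rho)-1_{\nu\sim\la}D^2\EE(u^{\underline\Lambda})\big)[P_\nu U,P_\la Z].
\]
We claim that
\begin{gather}
|R^\rho_{\nu\la}|\lesssim\Lambda^{-\frac\delta2}\la^\half\BB\,|P_\nu U|_2|P_\la Z|_2,\label{R1}\\
\Big|\int R^\rho_{\nu\la}\,dt\Big|\lesssim\Lambda^{-\frac\delta2}(1+\|u\|_{X^{s_0}})\|P_\nu U\|_{X_\nu}\|P_\la Z\|_{X_\la}.\label{R2}
\end{gather}
By \eqref{coef}, the coefficients in \eqref{d2} at $u^{\underline\Lambda}$ have spectrum in $|\xi|\le\Lambda/100$, up to errors $O(\Lambda^{-N})$. Together with Lemma~\ref{l:dn}(d), this shows that $D^2\EE(u^{\underline\Lambda})[P_\nu\cdot,P_\la\cdot]=O(\Lambda^{-N})$ when $\nu\not\sim\la$. So, up to such an error,
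\[
R^\rho_{\nu\la}=\int_{\underline\Lambda}^\rho D^3\EE(u^\kappa)[\D_\kappa u^\kappa,P_\nu U,P_\la Z]\,d\kappa.
\]
On the block $k/2<\kappa<k$, where $k\ge\underline\Lambda$, apply Proposition~\ref{p:cubic} to $P_ku$, $P_\nu U$ and $P_\la Z$. The largest frequency $L$ satisfies $k\ge L^{1-\eps}$, and the smallest satisfies $\mu\le\la$. Since $|P_ku|_\infty\lesssim k^{-7/4-\delta}\BB$,
\[
\NN k^{-s_0-\frac14}\lesssim L^{-\delta+C\eps},\qquad\mu^{\frac34}L^{\frac32}|P_ku|_\infty\lesssim L^{-\delta+C\eps}\la^\half\BB.
\]
Summing in $k$ proves \eqref{R1} and \eqref{R2}.

For the linearized equation, $\Xi(F,Z)=\sum_{\nu,\la}R^\infty_{\nu\la}(U,Z)$. For the full equation, write
\[
D\EE(u)P_\la Z=D\EE(u^{\underline\la})P_\la Z+\sum_{\nu>\underline\la}\frac2\nu\int_{\nu/2}^\nu D^2\EE(u^\rho)[P_\nu u,P_\la Z]\,d\rho.
\]
The first term is $O(\la^{-N})\|P_\la Z\|$, because \eqref{coef} and Lemma~\ref{l:dn}(d) give $\|\nabla\EE(u^\kappa)\|_{H^j}\lesssim\kappa^{j+2}$. Terms of $\bA$ with $\nu\le\underline\la$ occur only for bounded $\la$. Thus
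\[
\Xi(F,Z)=\sum_\la\Big(O(\la^{-N})\|P_\la Z\|+\sum_{\nu>\underline\la}\frac2\nu\int_{\nu/2}^\nu R^\rho_{\nu\la}(u,Z)\,d\rho\Big).
\]
In this sum the Sobolev weights cost $(\la/\nu)^{\sigma+1/4}\le\la^{\eps(\sigma+1/4)}\le\Lambda^{\delta/4}$.

The fixed time bounds now follow from \eqref{R1}. In particular $\|u\|_{X^{s_0}}\lesssim1$. For the integrated bounds, use \eqref{R2} and Lemma~\ref{l:L}(b) when $\Lambda>|I_0|^{-1/2}$. For the remaining $\Lambda$, use \eqref{R1} and $\int\BB\lesssim|I_0|^{1/2}$.
\end{proof}

\begin{proposition}\label{p:flow}
The flow of $\D_tU=\bL U$ is bounded on every $\HH^\sigma$, uniformly on $[0,T]$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{Aint}
\Big|\int\langle\D_t\bA\,U,Z\rangle\,dt\Big|\lesssim|I_0|^c\|U\|_{X^\sigma}\|Z\|_{X^{1-\sigma}}.
\end{equation}
Normalize both norms to $1$, and consider the terms of \eqref{At} with a fixed $\mu$. By \eqref{fixed} and Bernstein's inequality, they contribute $O(\mu^C|I_0|^{1/2})$.

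Alternatively, split $\D_tu=\bL u+F$. Lemmas~\ref{l:L} and~\ref{l:source} give
\[
\|P_\mu\bL u\|_{X_\mu}\lesssim\mu^{\frac14-\frac d2-\delta},\qquad|P_\mu F|_2\lesssim\mu^{-\frac34-\frac d2-\delta}\BB.
\]
Apply \eqref{integ} to the first part, and \eqref{fixed} with Bernstein's inequality to the second. By Lemma~\ref{l:L}(b), the contribution is $O(\mu^{-\delta/2})$. Summing the smaller of the two bounds over $\mu$ proves \eqref{Aint}.

For an integer $k\ge0$, let $\sigma_k=\half+\frac{3k}2$ and $E_k=\langle\bA\bL^kU,\bL^kU\rangle$. By Lemma~\ref{l:L}(a),
\[
E_k+C\|U\|^2_{\sigma_k-\frac34}\approx\|U\|_{\sigma_k}^2.
\]
Along the flow, the second term has derivative $O(\|U\|_{\sigma_k}^2)$. Since $\bA$ is symmetric and $J$ is antisymmetric,
\[
\frac{dE_k}{dt}=\langle\D_t\bA\,\bL^kU,\bL^kU\rangle+2\sum_{j<k}(-1)^{k-j}\langle\D_t\bA\,\bL^jU,\bL^{2k-j}U\rangle.
\]
By \eqref{Aint} and Lemma~\ref{l:L}(c), its integral over $I_0$ is $O(|I_0|^c\|U\|^2_{L^\infty\HH^{\sigma_k}})$. This bounds smooth solutions in $\HH^{\sigma_k}$ on short intervals, and then on $[0,T]$ by iteration, in both time directions.

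To see that smooth solutions exist, run the same argument with $\Pi\bA\Pi$ in place of $\bA$, where $\Pi=1_{|D|\le n}$, and let $n\to\infty$. Here \eqref{Aint} is replaced by $|\langle\D_t\bA\,U,Z\rangle|\le C_u\|U\|_\sigma\|Z\|_{1-\sigma}$, which follows from \eqref{fixed} because $u$ is smooth.

The flow preserves $\Xi$, so it is also bounded on $\HH^{-\half-\sigma_k}$. Interpolation gives every $\sigma$.
\end{proof}

\begin{proposition}\label{p:apriori}
Assume \eqref{hyp}. For every $\sigma\ge s_0$ and $0<r<\sigma-\frac d2+\frac1p$, we have on $[0,T]$
\[
\|u\|_{L^\infty\HH^\sigma}+\|u\|_{L^p(C^{r+1/2}\times C^r)}\lesssim1+\|u(0)\|_\sigma.
\]
Smooth solutions of the linearized equation satisfy $\|U\|_{L^\infty\HH^{-1/4}}\lesssim\|U(0)\|_{-\frac14}$.
\end{proposition}

\begin{proof}
If $\D_tZ=\bL Z$, then $\frac d{dt}\Xi(u,Z)=\Xi(F,Z)$. By duality, Proposition~\ref{p:flow} and Lemma~\ref{l:source}, we have on $I_0=[t_0,t_1]$
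\[
\|u\|_{X^\sigma}\lesssim1+\|u\|_{L^\infty\HH^\sigma}\lesssim1+\|u(t_0)\|_\sigma+|I_0|^c\|u\|_{X^\sigma}.
\]
Absorb the last term for short $I_0$ and iterate. The linearized bound is proved in the same way. Finally, Proposition~\ref{p:str}, Lemma~\ref{l:L}(b) and \eqref{invert} bound $|P_\la u|_\infty$ in $L^p_t$ by $\la^{\frac d2-\frac1p+\eps-\sigma-\frac14}\|u\|_{X^\sigma}$. This gives the H\"older estimate when $\eps$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{s:proof}
We use the classical theory for smooth data \cite{ABZ1,PN0}, which is proved by energy methods and holds equally on $\T^d$. Data in $H^\infty$ with positive depth have a unique $H^\infty$ solution. It continues as long as its Sobolev norms stay bounded and its depth stays bounded below. For large $\sigma$, solutions which are bounded in $\HH^{\sigma+3/2}$ depend on their data in a Lipschitz way in $\HH^\sigma$.

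Let $\mathcal D$ be the set of data in the theorem. It is convex. By the assumption on $s$, we can choose $\delta$ and an admissible exponent $p_0$ such that $s_0<s$ and $\frac32+\delta<s-\frac d2+\frac1{p_0}$.

\

\emph{Uniform bounds.} Take smooth data in $\mathcal D$. Suppose that on $[0,T]$ the solution has depth $h/2$ and satisfies \eqref{hyp} with $M=R+2$. Proposition~\ref{p:apriori} bounds $u$ in $L^\infty\HH^s$ and gives $\|\BB\|_{L^2}\lesssim T^{1/2-1/p_0}$. Interpolating with \eqref{ut} gives $\|u(t)-u(0)\|_{s_0}\lesssim T^c$. Both assumptions therefore improve if $T\le T(R,h)$. By continuity, the solution exists up to this time and obeys Proposition~\ref{p:apriori} for every $\sigma$.

Now join two smooth data in $\mathcal D$ by a segment. The solutions are Lipschitz in the parameter, with values in $H^1_t\HH^\sigma$ for every $\sigma$. Their derivative exists almost everywhere and solves the linearized equation. Hence
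\begin{equation}\label{lip}
\|u-u'\|_{L^\infty\HH^{-1/4}}\lesssim\|u(0)-u'(0)\|_{-\frac14}.
\end{equation}

\

\emph{Existence and continuity.} We argue as in \cite{IT}. For $u_0\in\mathcal D$ and large $\la$, let $u_{(\la)}$ be the solution with data $S_\la u_0$. These data have depth $\frac34h$, which suffices for the argument above. Put
\[
c_\la=\la^{-1}(1+\|S_{2\la}u_0\|_{s+1})+\|P_{2\la}u_0\|_s.
\]
This sequence is square summable, with tails that are uniformly small on compact sets of data. By Proposition~\ref{p:apriori} and \eqref{lip}, $u_{(2\la)}-u_{(\la)}$ is $O(\la c_\la)$ in $\HH^{s+1}$ and $O(\la^{-s-1/4}c_\la)$ in $\HH^{-1/4}$. These differences are thus almost orthogonal in $\HH^s$. So $u_{(\la)}$ converges in $C([0,T];\HH^s)$, uniformly on compact sets of data.

By interpolation, each map $u_0\mapsto u_{(\la)}$ is continuous into $C([0,T];\HH^s)$. Hence so is the limit, which we denote by $\Phi_tu_0$. By Lemma~\ref{l:dn}(a,b), the right side of \eqref{ww} passes to the limit, so $\Phi_tu_0$ is a solution. The depth bound, the Strichartz estimate, \eqref{lip} and the semigroup property also pass to the limit.

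\

\emph{Uniqueness.} The right side of \eqref{ww} is continuous from $\HH^{s_0}$ to $\HH^{-1/4}$. Indeed, $G(\eta)\psi$ is continuous in $H^{-1/2}$ by the energy estimate in the proof of Lemma~\ref{l:dn}(b), and it is bounded in $H^{s_0-1}$. So any solution $\tilde u\in L^\infty\HH^s$ with depth bounded below is $C^1$ in $\HH^{-1/4}$, and
\[
\|\tilde u(\tau+\tau')-\Phi_{\tau'}\tilde u(\tau)\|_{-\frac14}=o(\tau').
\]
Apply \eqref{lip} on a larger set $\mathcal D$. For small $t$, the Lipschitz function $\tau\mapsto\Phi_{t-\tau}\tilde u(\tau)$ then has zero derivative on $[0,t]$. Hence $\tilde u(t)=\Phi_t\tilde u(0)$, and iteration completes the proof. \qed

\section{Ill-posedness below the threshold}\label{s:ill}

We now prove Theorem~\ref{t:ill}. We take $\eta$ of mean zero, which is preserved by the flow. We also discard the mean of $\psi$, which does not affect the other modes. For $k\in\Z^2\setminus\{0\}$ let
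\[
\omega(k)=\sqrt{|k|+|k|^3},\qquad a_k=\Big(\frac{\omega}{2|k|}\Big)^\half\hat\eta(k)+i\Big(\frac{|k|}{2\omega}\Big)^\half\hat\psi(k).
\]
With normalized measure on $\T^2$, the system becomes $\dot a_k=-i\D\EE/\D\bar a_k$. Let $\|u\|_{\ell^p}$ be the $\ell^p$ norm of $\omega^{1/2}a$. The quadratic part of $\EE$ is $\|u\|_{\ell^2}^2\approx\|u\|_{1/2}^2$, and $\|u\|_{\ell^1}\lesssim\|u\|_\sigma$ for $\sigma>\frac32$.

\subsection{Stability}
Flatten the surface as in Lemma~\ref{l:dn}. The Lax-Milgram lemma then shows that $\EE$ extends to a bounded holomorphic function on a small ball of the complexified space $\ell^1$. Consider its Taylor term of degree $m$, written in the variables $\omega^{1/2}a$ and their conjugates. By Cauchy's estimates its coefficients are bounded by $C^m$. By translation invariance they are supported where the frequencies sum to zero. For $\|u\|_{\ell^1}$ small, Young's inequality therefore gives
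\begin{equation}\label{wiener}
D^2\EE(u)[U,U]\approx\|U\|_{\ell^2}^2,\qquad|D^3\EE(u)[Y,U,U]|\lesssim\|Y\|_{\ell^1}\|U\|_{\ell^2}^2.
\end{equation}
With weights, it also shows that on this ball $\nabla\EE$ is continuous from $\HH^s$ to the dual of $\HH^{1-s}$. A solution in $C_t\HH^s$ which stays in the ball has $\D_tu\in C_t\HH^{s-3/2}\subset C_t\HH^{1-s}$. Differentiating $\EE(S_\kappa u)$ and letting $\kappa\to\infty$, we see that it conserves $\EE$.

Let $u_a$ be smooth and small in $\ell^1$, with $\D_tu_a=J\nabla\EE(u_a)+\mathcal R$, and put $U=u-u_a$. As in \cite{Da}, we use the relative energy
\[
\mathcal F=\EE(u)-\EE(u_a)-D\EE(u_a)U\approx\|U\|_{\ell^2}^2.
\]
By the conservation of $\EE(u)$ and \eqref{wiener},
\begin{equation}\label{rel}
\begin{aligned}
\dot{\mathcal F}&=\big(D\EE(u)-D\EE(u_a)\big)(\D_tu_a-\mathcal R)-D^2\EE(u_a)[U,\D_tu_a]\\
&\lesssim\|\D_tu_a\|_{\ell^1}\mathcal F+\|\mathcal R\|_{\ell^2}\mathcal F^\half.
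\end{aligned}
\end{equation}

\subsection{A resonant chain}
For $b,b'\in\R^2$ and a sign $\iota$, say that $(b,b',\iota)$ interacts if
\[
|b+\iota b'|^{\frac32}=\big||b|^{\frac32}+\iota|b'|^{\frac32}\big|\ne0.
\]

\begin{lemma}\label{l:chain}
Let $|k_0|$ be large. For every $n$ there are pairwise nonparallel vectors $k_0,\dots,k_n$, $p_1,\dots,p_n$ in $\R^2$ with the following properties.
\begin{enumerate}[(a)]
\item $1<|p_j|<2$, $k_j=k_{j-1}+p_j$ and $|k_j|^{3/2}=|k_{j-1}|^{3/2}+|p_j|^{3/2}$.
\item Up to order, the only interactions among these vectors are $(k_{j-1},p_j,+)$, $(k_j,p_j,-)$ and $(k_j,k_{j-1},-)$.
\item As $\la\to\infty$, there are $K_j=\la k_j+o(\la)$ and $P_j=\la p_j+o(\la)$ in $\Z^2$ such that $K_j=K_{j-1}+P_j$ and $\omega(K_j)=\omega(K_{j-1})+\omega(P_j)+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction. Given $k=k_{j-1}$, the relation in (a) reads
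\[
2k\cdot p=(|k|^{\frac32}+|p|^{\frac32})^{\frac43}-|k|^2-|p|^2.
\]
On one side of $\R k$ it defines an analytic curve $\mathcal C$, parametrized by $|p|\in(0,2)$. As $p\to0$ we have $k\cdot p\approx|p|^{3/2}$. So $\mathcal C$ is not straight, and $p$ becomes orthogonal to $k$ in the limit.

Each unwanted interaction or parallelism implies an analytic equation on $\mathcal C$ (take fourth powers). We check that none of them holds identically. For parallelism this is because $\mathcal C$ is not straight. Next let $b\ne k$ be an earlier vector. If $(b,p,\iota)$ interacted for all small $p$, the terms of first order in $p$ would force $b\parallel k$. In the same way, $(k+p,b,\iota)$ would force $k+\iota b\parallel k$. Both contradict the induction hypothesis. The triples $(k,p,-)$ and $(k+p,p,+)$ are excluded by the strict convexity of $t\mapsto|k+tp|^{3/2}$. The triple $(k+p,k,+)$ does not interact for small $p$, and no vector interacts with itself.

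So only a discrete subset of $\mathcal C$ is excluded. Choose $p_j$ outside it, with $1<|p_j|<2$, at a point where $\mathcal C$ has nonzero curvature and a tangent of rational direction.

For (c), let $K_0$ be a lattice point nearest to $\la k_0$, and suppose that $K_{j-1}$ has been chosen. Use a basis of $\Z^2$ whose first vector is tangent to $\mathcal C$ at $p_j$. Near $p_j$, the curve associated with $K_{j-1}/\la$ is a graph $y=\phi(x)$ with $|\phi''|\approx1$. It has a critical point $x_\la$, at which the graph is within $o(1)$ of $p_j$. Let the integer $m$ range over $|m-\la x_\la|\le C\sqrt\la$. Then $\la\phi(m/\la)$ varies by more than $1$, in steps of size $O(\la^{-1/2})$. So some lattice point $P_j$ lies within $O(\la^{-1/2})$ of the dilated curve. Since $|\nabla\omega|\lesssim\la^{1/2}$ and $\omega(K)=|K|^{3/2}+O(1)$, this proves (c).
\end{proof}

The cubic part of $\EE$ is $\frac16D^3\EE(0)[u,u,u]$. In it, the coefficient of $\bar a_{K_j}a_{K_{j-1}}a_{P_j}$ is $\la^{9/4}(c_j+o(1))$. Here $c_j$ is $2^{3/2}$ times the symbol \eqref{msym}, evaluated at $q=0$, $\xi=(p_j,k_{j-1},-k_j)$ and $\iota=(+,+,-)$. At this point $\Omega=0$, and as $|k_j|\to\infty$, \eqref{mprime} gives
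\[
m'=\big(-\tfrac12+\tfrac43+o(1)\big)|k_j||p_j|^2.
\]
We fix $k_0$ large. Then, uniformly in $n$,
\[
|k_j|\approx j^{\frac23},\qquad c_j\approx|k_j|^\half\approx j^{\frac13}\qquad(1\le j\le n).
\]
The amplitudes will follow the real system
\begin{equation}\label{ode}
\dot\alpha_j=c_j\beta_j\alpha_{j-1}-c_{j+1}\beta_{j+1}\alpha_{j+1}\quad(0\le j\le n),\qquad
\dot\beta_j=-c_j\alpha_j\alpha_{j-1}\quad(1\le j\le n),
\end{equation}
where $c_0=c_{n+1}=0$.

\begin{lemma}\label{l:ode}
For large $n$ there are a solution of \eqref{ode} and a time $T_n$ such that
\[
\alpha(0)=(1,0,\dots,0),\qquad\sum_j\beta_j(0)^2\lesssim n^2,\qquad\sum_{j\ge n/8}\alpha_j(T_n)^2\ge\tfrac12.
\]
\end{lemma}

\begin{proof}
Take $\beta_j(0)=\Theta\sqrt j/c_j$, where $\Theta=C_0n^{1/3}$ and $C_0$ is large. Then $\sum\beta_j(0)^2\lesssim n^2$. The quantities $\sum\alpha_i^2$ and $\beta_j^2+\sum_{i\ge j}\alpha_i^2$ are conserved. Hence $|\beta_j-\beta_j(0)|\le1/\beta_j(0)$, and
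\[
|\Theta^{-1}c_j\beta_j-\sqrt j|\lesssim C_0^{-2}n^{-\half}.
\]
Use the time variable $\theta=\Theta t$. The functions $\pi_j=e^{-\theta^2/2}\theta^j/\sqrt{j!}$ solve $\pi_j'=\sqrt j\,\pi_{j-1}-\sqrt{j+1}\,\pi_{j+1}$. For $\theta\le\sqrt n/2$, the term $\pi_{n+1}$ is exponentially small in $n$. The equation for $\alpha$ is antisymmetric, so Duhamel's formula gives $\|\alpha-\pi\|_{\ell^2}\lesssim C_0^{-2}+o(1)$ on this range. At $\theta=\sqrt n/2$, the sequence $\pi_j^2$ is the Poisson distribution with mean $n/4$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t:ill}}
Fix a large $n$ and let $\la\to\infty$. Set
\[
A=n^{-\frac{13}{12}}\la^{-s-\frac14},\qquad\varepsilon=A\la^{\frac34},\qquad
t_\la=(A\la^{\frac94})^{-1}=n^{\frac{13}{12}}\la^{s-2},\qquad t_*=T_nt_\la.
\]
Then $\varepsilon\to0$, and $t_*\to0$ because $s<2$. Let $\omega_j=\omega(K_0)+\sum_{i\le j}\omega(P_i)=\omega(K_j)+O(1)$. Define $u_1$ by
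\[
a_{K_j}=A\alpha_j(t/t_\la)e^{-i\omega_jt},\qquad a_{P_j}=iA\beta_j(t/t_\la)e^{-i\omega(P_j)t},
\]
with all other modes equal to zero.

The quadratic terms of the equation at $u_1$ form a finite sum, of size $\varepsilon/t_\la$ in $\ell^2$. Those that come from the triads in Lemma~\ref{l:chain}(a) are cancelled by \eqref{ode}, up to $o(\varepsilon/t_\la)$. By Lemma~\ref{l:chain}(b), each of the others oscillates at a frequency which differs by $\gtrsim\la^{3/2}$ from that of the mode it forces. Dividing by these differences gives a correction $u_2=O(\varepsilon^2)$ which cancels them.

Let $u_a=u_1+u_2$. The detuning $\omega_j-\omega(K_j)$ leaves an error $O(\varepsilon)=o(\varepsilon/t_\la)$. The slow time derivative of $u_2$ and the terms of higher degree leave an error $O(\la^{3/2}\varepsilon^3)=O(\varepsilon^2/t_\la)$. Hence, on $[0,t_*]$,
\[
\|\mathcal R\|_{\ell^2}=o(\varepsilon/t_\la),\qquad\|\D_tu_a\|_{\ell^1}\lesssim_n1/t_\la.
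\]

Take $u_0=u_a(0)$, and recall that $\|u\|_s^2\approx\sum|k|^{2s+1/2}|a_k|^2$. By Lemma~\ref{l:ode},
\[
\|u_0\|_s\lesssim n^{-\frac1{12}}+o(1).
\]
Suppose that $u\in C([0,t_*];\HH^s)$ is a solution with this data and $\|u\|_s\le R$. As long as $u$ is small in $\ell^1$, conservation of energy gives $\|u\|_{\ell^2}\lesssim_n\varepsilon$. Interpolation with the $\HH^s$ bound then gives $\|u\|_{\ell^1}=o(1)$. By continuity this holds on all of $[0,t_*]$.

Now \eqref{rel} and Gronwall's inequality give $\|u(t_*)-u_1(t_*)\|_{\ell^2}=o(\varepsilon)$. Looking only at the modes $K_j$ with $j\ge n/8$, we find for large $\la$
\[
\|u(t_*)\|_s^2\gtrsim n^{-\frac{13}6}\,n^{\frac23(2s+\half)}\ge n^{\frac16},
\]
with a constant independent of $n$. Choose first $n$ and then $\la$ large. Then $\|u_0\|_s\le R^{-1}$ and $t_*\le R^{-1}$, while $\|u(t_*)\|_s>R$. This contradiction proves the theorem. \qed

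\begin{thebibliography}{99}

\bibitem{Ai0} A. Ai, Low regularity solutions for gravity water waves, \emph{Water Waves} 1 (2019).

\bibitem{Ai} A. Ai, Improved low regularity theory for gravity-capillary waves, arXiv:2308.16176.

\bibitem{AIT} A. Ai, M. Ifrim and D. Tataru, Two dimensional gravity waves at low regularity I: Energy estimates, arXiv:1910.05323.

\bibitem{ABZ1} T. Alazard, N. Burq and C. Zuily, On the water-wave equations with surface tension, \emph{Duke Math. J.} 158 (2011).

\bibitem{ABZ2} T. Alazard, N. Burq and C. Zuily, Strichartz estimates for water waves, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 44 (2011).

\bibitem{ABZ3} T. Alazard, N. Burq and C. Zuily, On the Cauchy problem for gravity water waves, \emph{Invent. Math.} 198 (2014).

\bibitem{Be} I. Bejenaru, The multilinear restriction estimate: a short proof and a refinement, arXiv:1601.03336.

\bibitem{BHHT} I. Bejenaru, S. Herr, J. Holmer and D. Tataru, On the 2D Zakharov system with $L^2$ Schr\"odinger data, \emph{Nonlinearity} 22 (2009).

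\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, On the multilinear restriction and Kakeya conjectures, \emph{Acta Math.} 196 (2006).

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, \emph{Amer. J. Math.} 126 (2004).

\bibitem{CHS} H. Christianson, V. M. Hur and G. Staffilani, Strichartz estimates for the water-wave problem with surface tension, \emph{Comm. Partial Differential Equations} 35 (2010).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, \emph{Invent. Math.} 181 (2010).

\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

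\bibitem{G} L. Guth, A short proof of the multilinear Kakeya inequality, \emph{Math. Proc. Cambridge Philos. Soc.} 158 (2015).

\bibitem{IT} M. Ifrim and D. Tataru, Local well-posedness for quasi-linear problems: a primer, \emph{Bull. Amer. Math. Soc.} 60 (2023).

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).

\bibitem{KR} S. Klainerman and I. Rodnianski, Improved local well-posedness for quasilinear wave equations in dimension three, \emph{Duke Math. J.} 117 (2003).

\bibitem{KoT} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, \emph{Comm. Pure Appl. Math.} 58 (2005).

\bibitem{L} D. Lannes, Well-posedness of the water-waves equations, \emph{J. Amer. Math. Soc.} 18 (2005).

\bibitem{MMT} J. Marzuola, J. Metcalfe and D. Tataru, Wave packet parametrices for evolutions governed by PDO's with rough symbols, \emph{Proc. Amer. Math. Soc.} 136 (2008).

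\bibitem{Me} G. M\'etivier, \emph{Para-differential calculus and applications to the Cauchy problem for nonlinear systems}, Edizioni della Normale, 2008.

\bibitem{N} H. Q. Nguyen, A sharp Cauchy theory for the 2D gravity-capillary waves, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017).

\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009).

\bibitem{PN0} T. de Poyferr\'e and Q.-H. Nguyen, A paradifferential reduction for the gravity-capillary waves system at low regularity and applications, \emph{Bull. Soc. Math. France} 145 (2017).

\bibitem{PN} T. de Poyferr\'e and Q.-H. Nguyen, Strichartz estimates and local existence for the gravity-capillary waves with non-Lipschitz initial velocity, \emph{J. Differential Equations} 261 (2016).

\bibitem{SW} G. Schneider and C. E. Wayne, Estimates for the three-wave interaction of surface water waves, \emph{European J. Appl. Math.} 14 (2003).

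\bibitem{T} D. Tataru, Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III, \emph{J. Amer. Math. Soc.} 15 (2002).

\bibitem{W} L. Wan, Low regularity well-posedness for two-dimensional deep water waves, arXiv:2410.05201.

\bibitem{Z} V. E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, \emph{J. Appl. Mech. Tech. Phys.} 9 (1968).

\end{thebibliography}

\end{document}
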